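\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{introthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\PP}{\mathbb P}\newcommand{\Af}{\mathbb A}
\newcommand{\CC}{\mathbb C}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}\newcommand{\kk}{\mathbf k}
\newcommand{\OO}{\mathcal O}\newcommand{\MM}{\mathcal M}
\newcommand{\LL}{\mathcal L}\newcommand{\HH}{\mathcal H}
\newcommand{\NN}{\mathcal N}\newcommand{\fa}{\mathfrak a}
\newcommand{\rat}{\dashrightarrow}
\DeclareMathOperator{\Cr}{Cr}\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\codim}{codim}

\title[Free factors of Cremona groups]{Rigid determinantal transformations of $\PP^n$ and free factors of Cremona groups}
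\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $n\ge4$ and let $\kk$ be an infinite field. We show that the Cremona group $\Cr_n(\kk)$ is the free product of a subgroup and a free group of rank $|\kk|$. The free generators are explicit maps of degree $n^2+n-1$, defined by general determinantal hypersurfaces. It follows that the automorphism group of this free group embeds in the outer automorphism group of $\Cr_n(\kk)$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Homomorphisms to free groups and free product structure}
Write $\Cr_n(\kk)$ for the group of birational self-maps of $\PP^n$ over a field $\kk$. The group $\Cr_2(\CC)$ is not simple, but it is not a non-trivial amalgam either \cite{CL}. For $n\ge3$ and $\kk\subset\CC$, Blanc, Lamy and Zimmermann \cite{BLZ} found quotients of $\Cr_n(\kk)$ that are free products of groups of order two. For $n\ge 4$, Lin and Shinder \cite{LS} mapped $\Cr_n(\CC)$ onto $\ZZ$, and Blanc, Schneider and Yasinsky \cite{BSY} mapped it onto a free group of uncountable rank.

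A free factor is much more than a quotient, because it has no relations with the rest of the group. Lamy and Zimmermann \cite{LZ} obtained free factors of $\Cr_2(\kk)$ over certain non-closed fields. Zikas \cite{Zik} then proved that
\[
\Cr_3(\CC)\cong G\ast\big(\ast_J\,\ZZ/2\ZZ\big)
\]
with $J$ uncountable. In both results the factors are generated by covering involutions, so they have order two. Here we construct free factors which are \emph{free groups}, in every dimension $n\geq 4$ and every characteristic.

Let $A(y)$ be a general $(n+1)\times(n+1)$ matrix of linear forms on $\PP^{n+1}$. Taking the right kernel and the left kernel of $A(y)$ gives two birational maps from the hypersurface $\{\det A=0\}$ to $\PP^n$. They differ by an element $\chi_A\in\Cr_n(\kk)$. Let $J$ be a set of representatives of the general matrices over $\kk$, up to transposition and changes of bases over $\overline\kk$. Let $F_J$ be the free group on $J$.

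\begin{introthm}\label{t1}
Let $n\ge4$ and let $\kk$ be an infinite field. Then $|J|=|\kk|$, and there is a split surjective homomorphism $\psi\colon\Cr_n(\kk)\to F_J$ such that
\begin{enumerate}
\item the maps $\chi_A$, $A\in J$, have degree $n^2+n-1$ and are sent to the free generators;
\item the kernel contains $\PGL_{n+1}(\kk)$, the de Jonqui\`eres maps, and all maps preserving a pencil of hyperplanes.
\end{enumerate}
\end{introthm}

This follows from our main result.

\begin{introthm}\label{t2}
Let $n\ge4$ and let $\kk$ be an infinite field. There is a subgroup $G$, containing the maps listed in Theorem \ref{t1}(2), such that
\[
\Cr_n(\kk)=G\ast\big(\ast_{A\in J}\langle\chi_A\rangle\big)\cong G\ast F_J .
\]
In particular $\Cr_n(\kk)\cong\Cr_n(\kk)\ast F_J$.
\end{introthm}

The proof has two parts. The first is a rigidity statement: on a general determinantal hypersurface of degree $n+1$ in $\PP^{n+1}$, mobile pluri-anticanonical systems have no maximal singularity (Proposition \ref{rigid}). It plays the role of the rigidity of the involutions in \cite{Zik}. We use Pukhlikov's hypertangent divisors and cone construction \cite{Puk}, local inequalities in the style of Corti \cite{Cor} and of the $8n^2$-inequality (see \cite{Puk}), and the projection method of de Fernex, Ein and Musta\c{t}\u{a} \cite{dFEM}. The main difficulty is that these hypersurfaces are singular in codimension three and have points of multiplicity about $\sqrt n$.

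The second part turns rigidity into a free product. Each $\chi_A$ defines a wall in the set of mobile linear systems, and distinct walls do not cross. The picture comes from the theory of relations between Sarkisov links \cite{Kal,BLZ}, but our argument needs neither the minimal model program nor resolution of singularities in dimension above two.

\subsection{Automorphisms that are not inner up to field automorphisms}
Call an automorphism of $\Cr_n(\kk)$ \emph{standard} if it is the composition of an inner automorphism and one induced by an automorphism of $\kk$. All automorphisms of $\Cr_2(\CC)$ are standard \cite{Des}, and so are those of $\Cr_n(\CC)$ that are Zariski homeomorphisms \cite{UZ}. Zikas \cite{Zik} found non-standard automorphisms of $\Cr_3(\CC)$ by permuting free factors. The same idea now gives the following.

\begin{introthm}\label{t3}
Let $n\ge4$ and let $\kk$ be an infinite field. The group $\Aut(F_J)$ acts on $\Cr_n(\kk)$, fixing $G$ pointwise, and no non-trivial element acts by a standard automorphism. In particular $\Aut(F_J)$ embeds in the outer automorphism group of $\Cr_n(\kk)$.
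\end{introthm}

\subsection{The range of the results}
Theorem \ref{t2} is false for $\Cr_2(\CC)$. We do not know whether $\ZZ$ is a free factor of $\Cr_3(\CC)$. This case and that of finite fields are discussed in Section \ref{ext}.

\section{Preliminaries}

In Sections 2 and 3 the ground field is algebraically closed, of any characteristic.

\subsection{Singularities of pairs}
Let $V$ be smooth. We write $a_V(F)$ for the log discrepancy of a prime divisor $F$ over $V$. For an ideal $\fa$ and $c\in\QQ_{>0}$, the pair $(V,\fa^c)$ is \emph{log canonical} (lc) if $c\ord_F\fa\le a_V(F)$ for all $F$. It is \emph{canonical} if $c\ord_F\fa\le a_V(F)-1$ for all exceptional $F$, and \emph{terminal} if these last inequalities are strict. The same words apply to $\QQ$-divisors and to linear systems. An effective $\QQ$-divisor of multiplicity at most $1$ at a point is lc and canonical there.

We use two consequences of the description of discrepancies by jet schemes. See \cite{EMY} for characteristic zero and \cite{IR,Zhu} for arbitrary characteristic.
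\begin{itemize}
\item \emph{Inversion of adjunction.} Let $T\subset V$ be smooth of codimension $s$, with ideal $I_T$, and suppose $\fa|_T\ne0$. The minimal log discrepancies of $(V,\fa^cI_T^s)$ and $(T,\fa^c|_T)$ along any proper closed subset of $T$ agree.
\item \emph{Semicontinuity.} In a family of effective $\QQ$-divisors on $(\Af^2,0)$, being lc at $0$ is an open condition.
\end{itemize}

\begin{lemma}\label{slice}
Suppose that $(V,\fa^c)$ is not canonical at an exceptional divisor $F$. Let $f\colon V\to V'$ be a morphism, $C$ the closure of the image of the centre of $F$, and $y\in C$ a general point. Let $T\subset V$ be smooth near $f^{-1}(y)$, of codimension greater than $\dim C$, cut out by functions pulled back from the maximal ideal of $y$. If $\fa|_T\neq0$, then $(T,\fa^c|_T)$ is not lc at some point of $f^{-1}(y)$.
\end{lemma}

\begin{proof}
On a normal model containing $F$, blow up a component of the fibre of $F\to C$ over $y$. The resulting divisor $F'$ is centred over $y$. It satisfies $a_V(F')=a_V(F)+\dim C$ and $\ord_{F'}\fa\ge\ord_F\fa$. Its log discrepancy for $(V,\fa^cI_T^{\codim T})$ is therefore less than $1+\dim C-\codim T\le0$. Apply inversion of adjunction.
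\end{proof}

\subsection{Projections}
The next lemma is a version of the projection inequality of \cite{dFEM}. We include a proof valid in every characteristic.

\begin{lemma}\label{proj}
Let $\pi\colon T\to U$ be a smooth morphism of relative dimension one between smooth varieties of positive dimension, and let $(U,\Theta)$ be lc, with $\Theta$ not necessarily effective. Let $D_1,D_2$ be effective divisors on $T$ without common component, and let $\fa$ be the ideal of $D_1\cap D_2$. Suppose that $x$ is isolated in its fibre in $D_1\cap D_2$, and that $(T,\fa^{1/m},\pi^*\Theta)$ is not lc at $x$. Then
\[
\Big(U,\ \Theta+\frac{1}{4m^2}\pi_*(D_1\cdot D_2)\Big)
\]
is not lc at $\pi(x)$. The push-forward is that of the germ at $x$.
\end{lemma}

\begin{proof}
Choose $F$ centred at $x$ with negative log discrepancy. The restriction of $\ord_F$ to $U$ is a multiple of $\ord_P$ for a prime divisor $P$ over $U$. Let $\alpha\ge0$ be the log discrepancy of $P$ for $(U,\Theta)$. Base change to the local ring of $P$ gives a regular surface with smooth special fibre $C_0$. Blow up points of it until $F$ appears and $\fa$ becomes $\OO(-\Phi)$.

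For a component $C$ of the special fibre, let $b_C$ be its multiplicity and $a_C$ its log discrepancy for $(T,\pi^*\Theta)$. For $C_0$ we have $(a,b)=(\alpha,1)$. Blowing up a point of a single component produces $(a+1,b)$, and blowing up a node produces the sum of the two pairs. By induction, $a_Cb_{C'}-a_{C'}b_C$ is a non-zero integer whenever $C$ and $C'$ meet, and every $C\ne C_0$ meets a component with smaller $a/b$. So there is a chain from $F$ to $C_0$ along which
\[
\sum\frac1{b_Cb_{C'}}\le d:=\frac{a_F}{b_F}-\alpha .
\]
Write $\Phi=\sum\varphi_Cb_CC$. Then $\varphi_{C_0}=0$ and $\varphi_F>m(\alpha+d)$. The whole fibre has degree zero on each exceptional curve. Together with Cauchy--Schwarz along the chain, this gives
\[
-\Phi^2=\sum_{\{C,C'\}}b_Cb_{C'}(C\cdot C')(\varphi_C-\varphi_{C'})^2\ge\frac{\varphi_F^2}{d}>m^2\frac{(\alpha+d)^2}{d}\ge4m^2\alpha .
\]
Finally, $-\Phi^2$ is the colength of $\fa$ on the surface, and this colength is $\ord_P\pi_*(D_1\cdot D_2)$.
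\end{proof}

\section{The construction}

Put $N=n+1\ge5$. Let $A(y)$ be an $N\times N$ matrix of linear forms on $\PP^N$, and set
\[
Z=\{\det A=0\}\subset\PP^N,\qquad X=\{(x,y): A(y)x=0\}\subset\PP^n\times\PP^N .
\]
Let $p\colon X\to\PP^n$ and $f\colon X\to Z$ be the projections, and let $L$ and $H$ be the pull-backs of the two hyperplane classes. The transposed matrix gives $X',p',L'$ over the same $Z$. Let $Z_r$ be the locus where $A$ has corank $r$.

We call $A$ \emph{general} if it and its transpose lie in a dense open set on which Propositions \ref{geom} and \ref{aut} and Lemma \ref{stalls} hold.

\begin{proposition}\label{geom}
For general $A$:
\begin{enumerate}
\item $X$ is smooth and irreducible, $-K_X=H$, $H^n=N$, and $f$ is a small resolution.
\item The singular locus $\Sigma=\bigcup_{r\ge2}Z_r$ of $Z$ is irreducible, of dimension $n-3$ and degree $N^2(N^2-1)/12$. It is cut out by forms of degree $N-1$.
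\item At $y\in Z_r$ there are \'etale coordinates $(z,u)$ on $\PP^N$, with $z$ an $r\times r$ matrix, in which $X$ is $\{zx=0,\ x\in\PP^{r-1}\}$. Thus $X$ is \'etale locally, along $f^{-1}(y)$, the total space of
\[
\Lambda=\Omega_{\PP^{r-1}}(1)^{\oplus r}\oplus\OO^{\oplus(N-r^2)} .
\]
\item $p$ is birational, $\Pic X=\ZZ L\oplus\ZZ H$, and $L'=nH-L$. The map $\chi_A=p\circ p'^{-1}$ has degree $n^2+n-1$.
\end{enumerate}
\end{proposition}

\begin{proof}
At a fixed $y$, the value and the first derivatives of $A$ are arbitrary. Having corank $r$ is a condition of codimension $r^2$. Failing to be transverse to that stratum has further codimension $\max(N-r^2+1,0)$. The total exceeds $N$, so a general $A$ is transverse to all the strata. Taking for $z$ the Schur complement of an invertible block gives (3). In particular $f^{-1}(Z_r)$ has codimension $r(r-1)$ in $X$.

Now (1) follows from Bertini's theorem and adjunction. For (2), $\Sigma$ is a general linear section, of positive dimension, of the variety of matrices of corank at least two. Its equations are the minors of size $N-1$, and its degree is classical \cite[Chapter 14]{Ful}.

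Write $A(y)x=B(x)y$, where $B$ has size $N\times(N+1)$. The locus where $B$ has corank $r$ has codimension $r(r+1)$, and its preimage in $X$ has codimension $r^2$. The locus of corank at least one is irreducible: it is the image of $\{\xi B(x)=0\}\subset\PP^n\times\PP^n$, a general complete intersection of dimension $n-2$. So $p$ is birational and contracts exactly one divisor. Its ramification divisor has class $NL-H$, which has degree $-1$ on the contracted lines. Hence $L,H$ is a basis of $\Pic X$. The adjugate matrix gives $L+L'=nH$. Since $H\cdot L^{n-1}=N$, the degree of $\chi_A$ is $nN-1$.
\end{proof}

Call two matrices \emph{equivalent} if they differ by invertible row and column operations, a linear change of $y$, and possibly transposition.

\begin{proposition}\label{aut}
Let $A,B$ be general, and let $\alpha\colon X_A\rat X_B$ be an isomorphism in codimension one. Then $A$ and $B$ are equivalent. If $A=B$, then $\alpha$ is the identity.
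\end{proposition}

\begin{proof}
The map $\alpha$ preserves $H=-K$, so it induces an isomorphism $Z_A\to Z_B$ and preserves degrees against $H^{n-1}$. We have $\alpha^*L=\pm L+bH$ and $L\cdot H^{n-1}=\binom N2$, so $\alpha^*L$ is $L$ or $L'$. The Koszul complex shows that the only $(1,1)$-forms vanishing on $X$ are the combinations of its $N$ equations. Thus
\[
B(hy)=\Phi(A(y)),\qquad\text{with }\Phi(M)=gMg'\text{ or }\Phi(M)=gM^{\mathsf T}g' .
\]
It remains to show that, for general $A=B$, the map $\Phi$ is of the first kind and $g,g',h$ are scalar.

For a square matrix $g$ put $\rho(g)=\min_\lambda\operatorname{rk}(g-\lambda)$. In size $N$, the projective classes with $\rho(g)=\rho$ depend on at most $\rho(2N-\rho)$ parameters. The classes of $g,g',h$ determine their relative scalar up to finitely many choices, since $h$ and $\Phi$ share an eigenvalue. For fixed $(h,\Phi)$, the solutions $A$ are the linear maps intertwining $h$ and $\Phi$. They have codimension at least
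\[
\max\big(N^2\rho(h),\ (N+1)\rho(\Phi)\big).
\]

Take $\Phi$ of the first kind, and put $\rho=\rho(h)$ and $\rho_1=\max(\rho(g),\rho(g'))$. Then $\rho(\Phi)\ge N\rho_1$. If $\rho_1\ge\max(\rho,1)$, there are at most $(6N-1)\rho_1<N(N+1)\rho_1$ parameters. If $\rho>\rho_1$, there are at most
\[
(\rho-1)(4N-2)+\rho(2N+2-\rho)<N^2\rho
\]
parameters. Both inequalities use $N\ge5$. So $\rho=\rho_1=0$ for general $A$.

If $\Phi$ is of the second kind, apply this to $\Phi^2$. Then $gg'^{\mathsf T}$ is scalar, so $\Phi$ is a multiple of a conjugate of transposition, and $\rho(\Phi)=\binom N2$. There are at most $2N^2+2N-1<(N+1)\binom N2$ parameters, so this does not occur for general $A$.
\end{proof}

\subsection{Multiplicities of cycles}
Let $y\in Z_r$. In affine coordinates centred at $y$, write $\det A=q_r+\dots+q_N$ with $q_c$ homogeneous of degree $c$. Put
\[
W_c=\{q_r=\dots=q_c=0\}\subset\Af^N,\qquad d_c=\dim W_c,\qquad d_{r-1}=N .
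\]
Call $c$ a \emph{stall} if $d_c=d_{c-1}$; otherwise $d_c=d_{c-1}-1$. Let $\sigma(y)$ be the sum of the $d_c$ over all stalls. The usual regularity condition would say that there are no stalls. It fails in large dimension, because $Z$ then contains large linear spaces. The following bound is enough for us.

\begin{lemma}\label{stalls}
For general $A$ and every $s$, the set $\{y\in Z_r:\sigma(y)\ge s\}$ has dimension at most $N-r^2-s$. In particular $\sigma(y)\le N-r^2$.
\end{lemma}

\begin{proof}
Fix a matrix $A_0$ of corank $r$, and let $V_c$ be the set of $M$ with $t^{c+1}\mid\det(A_0+tM)$. We claim that $V_c$ has codimension $c-r+1$. It is defined by that many homogeneous equations, so it suffices to treat $c=N$. A singular pencil has a kernel vector $x_0+\dots+x_lt^l$ with linearly independent coefficients \cite[Chapter XII]{Gan}. Up to scalars these depend on $r+lN-1$ parameters, and they impose $(l+1)N$ conditions on $M$. The claim follows.

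Fix a possible sequence $(d_c)$, and let $c(i)=\max\{c:d_c\ge i\}$ for $1\le i\le d_r$. Consider the tuples $(y,v_1,\dots,v_{d_r})$ with $y\in Z_r$, the $v_i\in\Af^N$ linearly independent, and $v_i\in W_{c(i)}$. For fixed $y$ and $v_i$, the matrices $A(y),A(v_1),\dots$ vary independently with $A$. So for general $A$ these tuples form a set of dimension at most
\[
N-r^2+\sum_i\big(N-c(i)+r-1\big).
\]
Over a point $y$ with the given sequence, they form a set of dimension at least $\sum_id_{c(i)}$. Indeed $d_{c(i)}\ge i$, so $v_i$ can be chosen outside the span of the earlier vectors. Now $d_c-(N-c+r-1)$ is the number of stalls not exceeding $c$. Summing this number over $c=c(i)$ counts each stall $c$ exactly $d_c$ times, which gives $\sigma(y)$. This proves the bound.
\end{proof}

Suppose there are $\kappa$ stalls. Each stall satisfies $d_c\ge N-c+r$ and $d_c\ge d_N=r-1+\kappa$. Hence
\begin{equation}\label{budget}
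\sum_{\text{stalls}}(N-c+r)\le\sigma(y),\qquad \kappa(\kappa+r-1)\le\sigma(y).
\end{equation}

\begin{lemma}\label{mult}
Let $A$ be general. Then $Z$ contains no linear space of dimension $n-2$. If $y\in Z_r$ and $\Gamma$ is an effective cycle on $Z$ of degree $Nt$, then $\mult_y\Gamma$ is at most
\begin{enumerate}
\item $2rt$, if $r\ge3$ and $\codim\Gamma=2$;
\item $\frac{16}3t$ or $\frac{20}3t$, if $r=2$ and $\codim\Gamma$ is $2$ or $3$ respectively;
\item $8t$, if $r=1$ and $\codim\Gamma\in\{2,3\}$;
\item $4t$, if $r=1$, $\codim\Gamma=2$ and $\sigma(y)\le3$.
\end{enumerate}
\end{lemma}

\begin{proof}
At a general point of such a linear space we would have $r=1$ and $\kappa=d_N\ge N-3\geq 2$. Then $\sigma\ge4$, whereas Lemma \ref{stalls} gives $\sigma\le2$.

For $r<c\le N$, consider the hypertangent polynomials
\[
\sum_{i=r}^{c-1}s_i\,(q_r+\dots+q_i),
\]
where $s_i$ is homogeneous of degree $c-1-i$. They have degree at most $c-1$, and on $Z$ they lie in $\mathfrak m_y^c$. The tangent cone at $y$ of their base locus in $Z$ lies in $W_c$. So a subvariety through $y$ of dimension greater than $d_c$ can be cut properly by one of them. Some component of the intersection then has its ratio $\mult_y/\deg$ multiplied by at least $c/(c-1)$. This ratio never exceeds $1$. Cutting repeatedly, we obtain
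\begin{equation}\label{hyper}
\mult_y\Gamma\le\frac{c_0\,t}{\prod_{\text{stalls }c>c_0}(1-1/c)},
\end{equation}
where $c_0$ is the first index with $d_{c_0}=\dim\Gamma$. If there is no such index, take $c_0=N$.

Put $S=\sum1/c$, summed over all stalls, so that the product in \eqref{hyper} is at least $1-S$. If all stalls are at least $c_1$, then
\[
S\le\frac{\kappa}{N}+\frac{1}{c_1N}\sum_{\text{stalls}}(N-c).
\]
By \eqref{budget}, every stall is at least $r^2+r$. So for $r\ge2$ we have $c_0=r+\codim\Gamma$.

If $r\ge3$, take $c_1=12$. By \eqref{budget}, $\sum(N-c)\le N-9-3\kappa$ and $N\ge9+\kappa(\kappa+2)\ge9(\kappa-1)$. Thus
\[
S\le\frac1{12}+\frac{3(\kappa-1)}{4N}\le\frac16 .
\]
Since $\frac65(r+2)\le2r$, this proves (1).

If $r=2$, take $c_1=6$. Then $\sum(N-c)\le N-4-2\kappa$ and $N\ge4+\kappa(\kappa+1)\ge8(\kappa-1)$. Thus
\[
S\le\frac16+\frac{2(\kappa-1)}{3N}\le\frac14,
\]
which proves (2).

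For (3), after cutting by a general hyperplane through $y$ we may assume $\codim\Gamma=3$. We may also assume $N\ge9$, since otherwise the bound is trivial. A stall before $c_0$ has $d_c\ge N-3$, so there is at most one and $c_0\in\{4,5\}$.
If $c_0=5$, the other stalls contribute at most $2$ to $\sigma(y)$. The only possible further stall is then $c=N$, and $5N/(N-1)\le8$.
If $c_0=4$, take $c_1=5$. Since $N\ge1+\kappa^2$, we get $S\le\frac15+\frac{4\kappa-1}{5N}\le\frac12$.

In (4) there is at most one stall. Either $c_0=4$ and there is no later stall, or $c_0=3$ and the product in \eqref{hyper} is at least $3/4$.
\end{proof}

\subsection{Rigidity}

\begin{proposition}\label{rigid}
Let $A$ be general, and let $\MM\subset|mH|$, $m>0$, be a linear system on $X$ without fixed components. Then $(X,\frac1m\MM)$ is canonical.
\end{proposition}

\begin{proof}
Suppose that canonicity fails at $F$. Let $D_1,D_2\in\MM$ be general, let $\fa$ be the ideal of $D_1\cap D_2$, and put $Y=D_1\cdot D_2$. The cycle $Y_Z=f_*Y$ has degree $Nm^2$. Let $C$ be the centre of $F$ on $Z$, and let $y\in C$ be general, of corank $r$. Put
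\[
e=\mult_yY_Z/m^2 .
\]
Replacing $D_1,D_2$ by general members of their pencil changes neither $\fa$ nor $Y$. We may therefore assume that they have the same order along each divisor considered below.

\medskip\noindent\textbf{Case 1:} $\codim C=2$.

Here $\mult_CD_i>m$, so $\deg C<N$. If $C$ contained $\Sigma$, cutting $C$ by a general form of degree $N-1$ through $\Sigma$ would give $\deg\Sigma<N(N-1)$, which is false. As $\Sigma$ is irreducible, a general curve section of $C$ misses $\Sigma$. Let $R$ be a component of this section.

We apply Pukhlikov's cone construction. Take the cone over $R$ with a general vertex, and the corresponding ruled surface over the normalisation $\tilde R$. On this surface $Z$ cuts out $\tilde R+R'$, where
\[
H\cdot R'=\tilde R\cdot R'=(N-1)\deg R .
\]
The curves $\tilde R$ and $R'$ meet where the ruling is tangent to $Z$. Since $Z$ is smooth along $R$, these points lie over smooth points of $R$. A general ruling meets $D_1$ only on $R$, so no component of $R'$ maps into $D_1$. Hence
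\[
m(N-1)\deg R=D_1\cdot R'\ge(\mult_RD_1)(N-1)\deg R,
\]
a contradiction.

\medskip\noindent\textbf{Case 2:} $\codim C=3$.

Let $T\subset X$ be the preimage of a general $\PP^3$ through $y$. By Proposition \ref{geom}(3), it is a surface smooth along $f^{-1}(y)$. By Lemma \ref{slice}, the restricted pair is not lc over $y$.

If $r=1$, Lemma \ref{proj} gives $e>4$. But $\sigma(y)\le3$ by Lemma \ref{stalls}, so this contradicts Lemma \ref{mult}(4).

If $r=2$, then $C=\Sigma$. Cutting $Y_Z$ by a general form of degree $N-1$ through $\Sigma$ gives $e\deg\Sigma\le N(N-1)$, so $e\le2/5$. The fibre $E=f^{-1}(y)$ is a $(-2)$-curve on $T$. Write $D_i|_T=\mu mE+D_i'$. Then $e=2\mu^2+D_1'\cdot D_2'/m^2$, where the intersection is counted along $E$. In particular $\mu<1$. Apply Lemma \ref{proj} with $E$ as a fibre and $\pi^*\Theta=\mu E$. It gives $e>2\mu^2+4(1-\mu)\ge2$, a contradiction.

\medskip\noindent\textbf{Case 3:} $\codim C\ge4$ and $r\le2$.

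Let $T$ be the preimage of a general $\PP^4$ through $y$. It is smooth along $f^{-1}(y)$, and by Lemma \ref{slice} the restricted pair is not lc over $y$. The threefold $f(T)$ is smooth at $y$ if $r=1$, and has an ordinary double point there if $r=2$.

Let $\tilde T$ be the blowup of $f(T)$ at $y$. Its exceptional divisor $E$ is a plane or a smooth quadric, of discrepancy $3-r$. Put $\mu=\ord_E(D_i)/m$ and write
\[
\tilde D_1\cdot\tilde D_2=\tilde Y_T+Y_E,\qquad\deg Y_E=(e-r\mu^2)m^2,
\]
where $Y_E$ is the part supported on $E$. Lemma \ref{mult} and the inequality $r\mu^2\le e$ give $\mu-3+r<1$. The pair formed by $(\tilde D_1,\tilde D_2)^{1/m}$ and $(\mu-3+r)E$ is not lc at some point $o\in E$.

Choose a smooth projection $\pi\colon(\tilde T,o)\to(\Af^2,0)$ with $E=\pi^{-1}(\bar E)$ for a line $\bar E$, in a general direction tangent to $E$. Then $\pi_*Y_E=(\mult_oY_E)\bar E$, and
\[
\mu-3+r+\frac{\mult_oY_E}{4m^2}\le\mu-3+r+\frac{e-r\mu^2}4\le\theta:=\frac e4-\frac1r\le1 .
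\]
By Lemma \ref{proj}, the pair $(\Af^2,\Delta+\theta\bar E)$ is not lc at $0$, where $\Delta=\pi_*\tilde Y_T/(4m^2)$. Put $I=(\Delta\cdot\bar E)_0$ and $\nu=\mult_0\Delta$. Inversion of adjunction gives $I>1$.

The number $4m^2I$ is the coefficient of a component $\Pi$ of the projectivised tangent cone of $Y_Z$ at $y$. Since $4<4I\le e\le8$, the component $\Pi$ is linear. Moreover $4m^2\nu$ is the multiplicity along $\Pi$ of the strict transform of $Y_Z$, because $T$ is a general transversal slice.

Take a general hyperplane containing the $(n-2)$-plane spanned by $y$ and $\Pi$. It meets $Y_Z$ properly, by the first assertion of Lemma \ref{mult}. The intersection has multiplicity at least $(e+4\nu)m^2$ at $y$. So Lemma \ref{mult} gives
\[
e+4\nu\le8\quad\text{if }r=1,\qquad e+4\nu\le\tfrac{20}3\quad\text{if }r=2 .
\]
If $r=1$, then $\Delta+\theta\bar E$ has multiplicity at most $1$, so it is lc, a contradiction.

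If $r=2$, then $4<e\le16/3$. Both $\Delta/I+\bar E$ and $\Delta/\nu$ are lc at $0$. Their convex combination with weights $\theta$ and $1-\theta$ contains $\Delta$ with coefficient
\[
\frac\theta I+\frac{1-\theta}\nu\ge\frac{e-2}e+\frac{6-e}{20/3-e}\ge1 .
\]
The last inequality amounts to $e^2-8e+40/3\le0$, which holds on $[4,16/3]$. So $\Delta+\theta\bar E$ is lc, again a contradiction.

\medskip\noindent\textbf{Case 4:} $r\ge3$.

\emph{Step 1: choice of the small resolution.} Blow up $f^{-1}(y)=\PP^{r-1}$ in $X$. The exceptional divisor $E$ is the bundle of lines in $\Lambda$. Put $h=-E|_E$. The system $|h|$ is a small resolution of the projectivised tangent cone $\{\det z=0\}$, and
\[
h^{n-1}=r,\qquad L\cdot h^{n-2}=\binom r2 .
\]
Write $\tilde D_1\cdot\tilde D_2=\tilde Y+Y_E$, where $Y_E$ is a divisor on $E$. Put $\mu=\ord_E(D_i)/m$ and $\bar Y=\tilde Y\cdot E$. Intersecting with $E$ gives
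\[
\bar Y\equiv h\cdot(\mu^2m^2h+Y_E)=m^2\,h\cdot(ah+bL)
\]
for some $a,b\in\QQ$.

The class $\mu^2m^2h+Y_E$ on $\{\det z=0\}$ is the same whether we compute with $X$ or with $X'$. On this hypersurface $L+L'=(r-1)h$. So passing to $X'$ changes the sign of $b$, and it does not change discrepancies. We may therefore assume $b\ge0$. Then $e=ra+\binom r2b\ge r(a+b)$, and Lemma \ref{mult}(1) gives
\begin{equation}\label{ab}
a+b\le2 .
\end{equation}

\emph{Step 2: degeneration.} The centre of $F$ on $X$ has codimension at least $r(r-1)\ge6$. Let $x$ be a general point of it over $y$. Trivialising $\Lambda$ gives \'etale coordinates $(x',z')\in\Af^{r-1}\times\Af^{N-r}$ at $x$. By Lemmas \ref{slice} (with the identity morphism) and \ref{proj}, the cycle $Y$ has the following property.
\begin{itemize}
\item[$(*)$] Let $T$ be a linear $3$-space meeting $Y$ properly, and let $\pi\colon T\to\Af^2$ be a linear projection that is finite on $Y\cap T$ at $0$. Then $\pi_*(Y\cdot T)/(4m^2)$ is not lc at $0$.
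\end{itemize}
This property is invariant under linear maps. By semicontinuity it passes to flat limits under rescaling of the coordinates.

First rescale $z'$, passing to the normal cone along $\{z'=0\}$. The limit is the cone over $\bar Y$. Then rescale $x'$, passing to the normal cone along $\{x'=0\}$. We obtain a cycle $Y_1$ which satisfies $(*)$ and is homogeneous in both $x'$ and $z'$.

For $i=0,1,2$, let $m^2\beta_i$ be the intersection number of $Y_1$ with the product of a general affine $i$-plane in $\Af^{r-1}$ and a general affine $(2-i)$-plane in $\Af^{N-r}$. These are the bidegrees of $Y_1$. Thus $\deg Y_1=m^2(\beta_0+\beta_1+\beta_2)$, and every coefficient of $Y_1$ is at most $m^2\max_i\beta_i$.

\emph{Step 3: bounds for the bidegrees.} The bundle $\Lambda(1)$ is globally generated, of rank at least $6$. Over a general linear $\PP^i\subset\PP^{r-1}$, take $3-i$ general sections of it. They define a subbundle $\OO(-1)^{\oplus(3-i)}$ of $\Lambda$, hence a surface $S\cong\PP^i\times\PP^{2-i}$ in $E$. On $S$ we have $h=\OO(1,1)$ and $L=\OO(1,0)$. Global generation ensures that a general such $S$ meets $\bar Y$ properly.

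In our chart, take for $\PP^i$ a general affine $i$-plane multiplied by a scalar $\tau$. Rescale $x'$ by $\tau^{-1}$ and let $\tau\to0$. Then $\bar Y$ tends to the projectivisation of $Y_1$, and $S$ tends to the product of that plane with a general linear $\PP^{2-i}$. Isolated intersections persist under deformation, so $m^2\beta_i\le\bar Y\cdot S$. With \eqref{ab} and $b\ge0$, this gives
\[
\beta_0\le a\le2,\qquad\beta_1\le2a+b\le4,\qquad\beta_2\le a+b\le2 .
\]

For general $T$ and $\pi$, the divisor $\pi_*(Y_1\cdot T)/(4m^2)$ is therefore a sum of lines through $0$, with coefficients at most $1$ and total multiplicity at most $2$. One blowup shows that it is lc. This contradicts $(*)$.
\end{proof}

\section{Consequences}

Now let $\kk$ be an infinite field, and let $J$ be as in the introduction. Each equivalence class of matrices lies in a proper closed subset of the space of matrices, since $N^2(N+1)>2N^2+(N+1)^2$. The $\kk$-points of an affine space are not covered by fewer than $|\kk|$ proper closed subsets. Hence $|J|=|\kk|$. Linear systems and divisors below are taken over $\overline\kk$.

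\subsection{Walls}
A \emph{wall} is a pair $W=(g,A)\in\Cr_n(\kk)\times J$. We write $X_W$ for $X_A$ with the marking $g\circ p\colon X_A\rat\PP^n$. The Cremona group acts freely on walls by left multiplication. By Proposition \ref{aut}, if the markings identify $X_W$ and $X_{W'}$ in codimension one, then $W=W'$.

A \emph{system} will mean a linear system on $\PP^n$ of positive dimension without fixed components. The sum of two systems is spanned by the sums of their members. For a system $\MM$, write the class of its strict transform on $X_W$ as $\ell_W(\MM)L+mH$. Let $\delta_W(\MM)$ be the degree of this class against $H^{n-1}$. It is a positive integer, because $f$ contracts no divisor. Both $\ell_W$ and $\delta_W$ are additive.

We say that $\MM$ \emph{lies on} $W$ if $\ell_W(\MM)=0$. We say that $W$ \emph{separates} $\MM$ and $\MM'$ if $\ell_W(\MM)\ell_W(\MM')<0$. In that case $a\MM+b\MM'$ lies on $W$ for some integers $a,b>0$.

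Let $\LL$ be the system of hyperplanes, and let $\HH_W$ be the system given by $|H|$ on $X_W$. The \emph{ends} of $W=(g,A)$ are $g\LL$ and $g\chi_A\LL$. Their classes are $L$ and $nH-L$, so $W$ separates them.

The next lemma is a form of the Noether--Fano inequality.

\begin{lemma}\label{NF}
Suppose that $\MM$ lies on $W$, with class $mH$. Let $V$ be a smooth projective birational model of $\PP^n$, and let $\MM_V$ be the strict transform of $\MM$.
\begin{enumerate}
\item $K_V+\frac1m\MM_V$ is $\QQ$-linearly equivalent to an effective divisor.
\item If $(V,\frac1m\MM_V)$ is terminal and $V$ has Picard number two, then $V\rat X_W$ is an isomorphism in codimension one.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $X=X_W$ and $\epsilon(F)=a_X(F)-1-\frac1m\ord_F\MM_X$. By Proposition \ref{rigid}, $\epsilon(F)\ge0$. On a normal model $T$ dominating $X$ and $V$ we have
\[
K_T+\tfrac1m\MM_T\sim_\QQ\sum_F\epsilon(F)F .
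\]
The push-forward $\Delta$ of the right side to $V$ proves (1). An exceptional divisor which is $\QQ$-linearly trivial is zero, so
\[
\epsilon(F)=a_V(F)-1-\tfrac1m\ord_F\MM_V+\ord_F\Delta .
\]
In the situation of (2), this is positive whenever $F$ is exceptional over $V$. It is zero for the prime divisors of $X$. So every prime divisor of $X$ appears on $V$. As the Picard numbers agree, the converse holds too.
\end{proof}

\begin{lemma}\label{walls}
Let $W\ne W'$ be walls.
\begin{enumerate}
\item The two ends of $W$ and the system $\HH_W$ are strictly on the same side of $W'$. In particular, no system $g\LL$ lies on a wall.
\item If $\MM$ lies on $W$, then $W'$ does not separate $\MM$ from $\HH_W$.
\item If $W'$ separates $g\LL$ from $\HH_W$, then $\delta_{W'}(g\LL)<\delta_W(g\LL)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A non-zero, non-negative combination of one end and $\HH_W$ is base point free on $X_A$ or on $X_A'$. If it lay on $W'$, Lemma \ref{NF}(2) would give $W'=W$.

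(2) Otherwise some $\NN=a\MM+b\HH_W$, with $a,b>0$, lies on both walls. Let its classes be $mH$ on $X_W$ and $m'H$ on $X_{W'}$. Lemma \ref{NF}(1), applied in both directions, gives $m=m'$. For $F$ exceptional over $X_W$, Proposition \ref{rigid} applied to $a\MM$ gives
\[
\ord_F\NN_{X_W}\le(m-b)\big(a_{X_W}(F)-1\big).
\]
So $(X_W,\frac1m\NN_{X_W})$ is terminal. Lemma \ref{NF}(2) then gives $W=W'$, a contradiction.

(3) Choose $a,b>0$ such that $\NN=a\,g\LL+b\HH_W$ lies on $W'$, with class $mH$. On $X_W$, the class of $\NN$ minus $mH$ is $\QQ$-effective by Lemma \ref{NF}(1). It is non-zero, since $\ell_W(g\LL)\ne0$. Taking degrees,
\[
a\,\delta_W(g\LL)+bN>mN=a\,\delta_{W'}(g\LL)+b\,\delta_{W'}(\HH_W).
\]
On a common model, $\HH_W$ and $\HH_{W'}$ are nef of volume $N$. The Khovanskii--Teissier inequality \cite[\S1.6]{Laz} gives $\delta_{W'}(\HH_W)\ge N$, and (3) follows.
\end{proof}

\subsection{Free product structure}

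\begin{proof}[Proof of Theorem \ref{t2}]
Let $S(h)$ be the set of walls separating $\LL$ from $h\LL$. Then $S(hh')$ is the symmetric difference of $S(h)$ and $hS(h')$. Hence
\[
G=\{g:S(g)=\emptyset\}
\]
is a subgroup, and it contains $\PGL_{n+1}(\kk)$. By Lemma \ref{walls}(1), $S(\chi_A)$ consists of the single wall $(1,A)$.

\emph{Finiteness of $S(h)$.} Let $W,W'\in S(h)$ be distinct. By Lemma \ref{walls}(1), the wall $W'$ separates $\HH_W$ from $\LL$ or from $h\LL$. By Lemma \ref{walls}(3), either $\delta_{W'}(\LL)<\delta_W(\LL)$ or $\delta_{W'}(h\LL)<\delta_W(h\LL)$. The same holds with $W$ and $W'$ exchanged. So the pairs $(\delta_W(\LL),\delta_W(h\LL))$, $W\in S(h)$, are pairwise incomparable in $\mathbb N^2$. Such a family is finite.

\emph{Generation.} Suppose $S(h)\ne\emptyset$, and choose $W=(g,A)\in S(h)$ with $\delta_W(\LL)$ minimal. Let $g_1\in\{g,g\chi_A\}$ be such that $W\notin S(g_1)$. We claim that $g_1\in G$.

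If $W'\in S(g_1)$, then $W'$ separates $\LL$ from $\HH_W$ by Lemma \ref{walls}(1). So $\delta_{W'}(\LL)<\delta_W(\LL)$. Some positive combination of $\LL$ and $h\LL$ lies on $W$, and by Lemma \ref{walls}(2) it is weakly on the side of $W'$ containing $\HH_W$. This forces $W'\in S(h)$, contradicting minimality. The claim follows.

The other element of $\{g,g\chi_A\}$ is $g_1\chi_A^{\pm1}$, and its set of walls is $\{W\}$. Writing $h=g_1\chi_A^{\pm1}h'$, we get $|S(h')|=|S(h)|-1$. By induction, $G$ and the $\chi_A$ generate $\Cr_n(\kk)$.

\emph{Absence of relations.} Consider a reduced word
\[
h=g_0\chi_{A_1}^{\varepsilon_1}g_1\cdots\chi_{A_s}^{\varepsilon_s}g_s,\qquad s\ge1,\quad\varepsilon_i=\pm1,\quad g_i\in G .
\]
Reduced means that $g_i\ne1$ whenever $A_i=A_{i+1}$ and $\varepsilon_i=-\varepsilon_{i+1}$. Let $h_i$ be the initial segment ending with $g_i$, and put $\LL_i=h_i\LL$. Exactly one wall $W_i$ separates $\LL_{i-1}$ from $\LL_i$. With respect to every other wall, these two systems are on the side of $\HH_{W_i}$.

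Suppose $W_i=W_{i+1}$. Then $A_i=A_{i+1}$. Since the action on walls is free, $g_i=1$ if the two signs differ, and $g_i=\chi_{A_i}^{\mp1}$ if they agree. The first is excluded because the word is reduced, and the second because $\chi_{A_i}\notin G$.

Suppose next that $W_i=W_j$ with $j-i\ge2$ minimal. Then $W_{i+1}$ occurs just once among $W_{i+1},\dots,W_{j-1}$, so it separates $\LL_i$ from $\LL_{j-1}$. But both are on the side of $\HH_{W_i}$, a contradiction. Thus the $W_i$ are distinct, $|S(h)|=s$, and $h\ne1$. This proves the free product decomposition.

\emph{Elements of $G$.} Let $\mathcal P$ be a pencil of hyperplanes. All non-negative combinations of $\LL$ and $\mathcal P$ are base point free on the blowup $V$ of its base locus. This variety has Picard number two and $h^0(-K_V)>N+1=h^0(-K_X)$. By Lemma \ref{NF}(2), $\mathcal P$ and $\LL$ are strictly on the same side of every wall. So $g\mathcal P=\mathcal P$ implies $g\in G$.

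In suitable affine coordinates, a de Jonqui\`eres map lies in
\[
\PGL_2\big(\kk(x_1,\dots,x_{n-1})\big)\rtimes\Cr_{n-1}(\kk).
\]
The first factor fixes $x_1$ and the second fixes $x_n$, so both lie in $G$.

The last assertion of the theorem follows from $F_J\cong F_J\ast F_J$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Let $\psi$ be the projection $G\ast F_J\to F_J$. The degree of $\chi_A$ was computed in Proposition \ref{geom}.
\end{proof}

\subsection{Inner and field automorphisms}

\begin{proof}[Proof of Theorem \ref{t3}]
By Theorem \ref{t2}, each automorphism of $F_J$ extends by the identity on $G$. It suffices to show that a standard automorphism fixing $G$ pointwise is trivial.

Such an automorphism is conjugation by an automorphism $\alpha$ of the field $\kk(x_1,\dots,x_n)$ that preserves $\kk$ and commutes with $G$. The group of $\kk(x_i)$-automorphisms lies in $G$, and its fixed field is $\kk(x_i)$. So $\alpha$ preserves $\kk(x_i)$. There it induces a semilinear projectivity commuting with $\PGL_2(\kk)$. Every point of $\PP^1(\kk)$ is the only fixed point of its stabiliser, so this projectivity fixes all of $\PP^1(\kk)$ and is the identity. This holds for every $i$, so $\alpha$ is the identity.
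\end{proof}

\subsection{Extensions of the construction}\label{ext}
The decomposition in Theorem \ref{t2} uses the infinitude of $\kk$ only to find general matrices. For fixed $n$, the generality conditions are constructible over $\ZZ$ and hold on a dense set in every characteristic. The bad matrices therefore lie in a hypersurface whose degree is bounded in terms of $n$. Consequently, for each $n\ge4$, the decomposition holds with $J$ finite and non-empty over all but finitely many finite fields. We have not treated the remaining ones.

For $n=3$, Proposition \ref{rigid} is false. The hypersurface $Z$ is then a quartic with twenty nodes, and projection from a node defines a birational involution with a maximal singularity at that node. A free factor $\ZZ$ of $\Cr_3(\CC)$, if there is one, requires a different construction.

\end{document}
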